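\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tH}{\tilde H}
\DeclareMathOperator{\hur}{hur}
\DeclareMathOperator{\rank}{rank}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}

\title{Higher homotopy groups are uncomputable\\ when the fundamental group is $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homotopy groups of a finite simplicial complex can be computed if its fundamental group is finite. We show that they cannot be computed if it is $\Z^2$. There is a fixed $4$-dimensional complex $Y$ with $\pi_1(Y)=\Z^2$ for which it is undecidable whether a given map $S^4\to Y$ is null-homotopic. For every fixed $k\ge 87$, it is undecidable whether a given complex with fundamental group $\Z^2$ has $\pi_k=0$, even if $\pi_k$ is promised to be trivial or of a known prime order. In every dimension $d\ge 11$, some closed manifold cannot be recognized among the closed manifolds with fundamental group $\Z^2$. The first and third results hold for every finitely presented group containing $\Z^2$.

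In the other direction, we give an algorithm that decides whether an element of $\pi_k(Y)$ has finite order whenever $\pi_1(Y)$ is virtually free. For polycyclic fundamental groups, this problem is therefore decidable exactly in the virtually cyclic case.
\end{abstract}

\section{Introduction}

Which spaces have computable homotopy groups? The fundamental group of a finite complex can have an unsolvable word problem \cite{Novikov}, so some assumption is needed. The usual one is that the fundamental group is trivial. This paper asks how far that assumption can be relaxed.

\heading{Computing higher homotopy groups.}
Brown \cite{Brown} proved in 1957 that $\pi_k(Y)$ is computable for a $1$-connected finite complex $Y$. \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek and Wagner \cite{CKMVW} did this in polynomial time for each fixed $k$. The problem is hard when $k$ is allowed to grow \cite{Anick,Matousek}. For $1$-connected targets, homotopy of two given maps is also decidable \cite{FV}, while extendability of maps is in general not \cite{ext-hard,Manin}. By passing to the universal cover, one can compute $\pi_k(Y)$ whenever $\pi_1(Y)$ is finite.

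For an infinite fundamental group, the familiar obstructions are undecidable problems about the group itself. For instance, the permutation module on the cosets of a finitely generated subgroup can be built into $\pi_2$, and membership in such a subgroup is undecidable already in a product of two free groups \cite{Mihailova}. Nothing of this kind happens in $\Z^2$. Its group ring is Noetherian, and linear algebra over it is effective, as it is for every polycyclic group \cite{BCM}. So one can calculate in all homology groups of the universal cover, and in particular in $\pi_2$. One might expect the higher homotopy groups to follow, as they do in the $1$-connected case. They do not.

When $\pi_1(Y)$ is infinite, $\pi_k(Y)$ need not be finitely generated, and ``computing'' it could mean several things. We rule out two of the weakest meanings. The first is the \emph{word problem}: given a simplicial map from a subdivision of the boundary of the $(k+1)$-simplex to $Y$, decide whether it is null-homotopic.

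\begin{theorem}\label{t:word}
Let $k\ge4$, and let $\Gamma$ be a finitely presented group containing $\Z^2$. There is a finite $k$-dimensional simplicial complex $Y$ with $\pi_1(Y)\cong\Gamma$ such that the word problem in $\pi_k(Y)$ is undecidable. It stays undecidable under the promise that the given class is either zero or of infinite order.
\end{theorem}

The second is to determine the isomorphism type of $\pi_k(Y)$ in cases where the group is known to be finite.

\begin{theorem}\label{t:type}
Fix $k\ge 87$ and a prime $p>2^k$. There is no algorithm that, given a finite simplicial complex $Y$ with $\pi_1(Y)\cong\Z^2$ and with $\pi_k(Y)$ equal to $0$ or $\Z/p$, decides which of the two cases holds.
\end{theorem}

It does not help to supply the algorithm with an isomorphism $\pi_1(Y)\cong\Z^2$, since our complexes come with one. We have not optimized the numerical bounds.

\heading{Remark: simple spaces.}
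It is observed in \cite{CKMVW} that their polynomial-time algorithm also works if $\pi_1(Y)$ is Abelian and acts trivially on the higher homotopy groups. By Theorem~\ref{t:type}, without the condition on the action there is no algorithm at all.

\heading{Recognizing manifolds.}
Markov \cite{Markov} derived the undecidability of the homeomorphism problem from the impossibility of recognizing the fundamental group. Nabutovsky and Weinberger \cite{NW} showed that every closed $1$-connected PL manifold of dimension at least $5$ can be recognized among $1$-connected manifolds. With fundamental group $\Z^2$, undecidability returns.

\begin{corol}\label{c:man}
Let $d\ge11$, and let $\Gamma$ be a finitely presented group containing $\Z^2$. There is a closed PL $d$-manifold $M$ with $\pi_1(M)\cong\Gamma$ such that no algorithm decides whether a given triangulated closed $d$-manifold with fundamental group $\Gamma$ is homeomorphic to $M$. The same holds for PL homeomorphism and for homotopy equivalence.
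\end{corol}

\heading{An algorithm for virtually free groups.}
The group $\Z^2$ cannot be replaced by $\Z$ in Theorem~\ref{t:word} as stated. A group is \emph{virtually free} if it has a free subgroup of finite index.

\begin{theorem}\label{t:free}
There is an algorithm that, given $k\ge2$, a connected finite simplicial complex $Y$ with virtually free fundamental group, and a map $f\colon S^k\to Y$, decides whether $[f]$ has finite order in $\pi_k(Y)$.
\end{theorem}

A virtually polycyclic group is either virtually cyclic or contains $\Z^2$, and a right-angled Artin group is either free or contains $\Z^2$. So Theorems~\ref{t:word} and~\ref{t:free} give a dichotomy.

\begin{corol}
Let $k\ge4$, and let $\Gamma$ be virtually polycyclic or a right-angled Artin group. Vanishing of a given element of $\pi_k(Y)\otimes\Q$ is decidable for finite complexes $Y$ with fundamental group $\Gamma$ if and only if $\Gamma$ is virtually free.
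\end{corol}

Theorem~\ref{t:free} says nothing about torsion: we do not know whether the integral word problem is decidable when $\pi_1(Y)=\Z$. We also do not treat $\pi_3$, or groups such as those of closed hyperbolic surfaces.

\heading{Methods.}
We build $Y$ so that the spheres in its universal cover are indexed by lines in the plane, on which $\Z^2$ acts by translation. Up to translation there are only finitely many pairs of lines with two given distinct slopes. So finitely many cells of $Y$ can impose relations on the Whitehead products of \emph{all} such pairs. Three lines, however, bound a triangle, whose size is an integer that translations preserve. A relation at one vertex of the triangle turns a side about that vertex, and this changes the size by an affine function. Triple Whitehead products can therefore iterate maps of Collatz type, and Conway \cite{Conway} showed that such iterations are unpredictable. For example, the construction gives an explicit $4$-dimensional complex, with classes $\xi_1,\xi_2,\ldots$ in $\pi_4$ that are all equal if and only if the Collatz conjecture holds.

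Several ingredients have precedents. Cells attached along Whitehead products encode algebra in \cite{Anick,ext-hard}. Our encoding of register machines goes back to Minsky \cite{Minsky} and Conway; see \cite{KurtzSimon} for questions about all orbits of such maps. The closest algebraic relatives of Theorem~\ref{t:word} that we know are the solvable groups and Lie algebras with unsolvable word problem built from Minsky machines, by Kharlampovich and others \cite{Kharlampovich,KS}. The proof of Theorem~\ref{t:free} adapts two tools from group theory, Stallings's folds \cite{Stallings} and Neumann's permutational products \cite{Neumann}.

\section{A toolbox}

We use standard facts about Whitehead products and loop spaces from \cite{Whitehead}. Homology has integer coefficients unless stated otherwise, and $\hur$ is the Hurewicz map.

\subsection{Affine systems}

An \emph{affine system} $\cA$ is a finite list of rules, each of one of the forms
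\[
an+b\sim a'n+b'\qquad\text{or}\qquad an+b\sim *,
\]
where $a,b,a',b'$ are integers and $n$ is a variable. The system defines a graph on the vertex set $\Z$. A rule of the first kind joins $an+b$ to $a'n+b'$ for all $n\in\Z$. A rule of the second kind declares all the vertices $an+b$ \emph{dead}.

For $R=\Z$ or $R=\Z/p$, let $V_R(\cA)$ be the $R$-module with generators $e_z$, $z\in\Z$, subject to $e_z=e_{z'}$ for every edge $zz'$ and to $e_z=0$ for every dead $z$. It is free on the components that contain no dead vertex.

\begin{lemma}\label{l:affine}
{\rm(a)} There is an affine system $\cA$ for which it is undecidable whether $e_z=0$ in $V_\Z(\cA)$, where $z$ is the input.

{\rm(b)} Given a register machine $\mathsf M$, one can compute an affine system $\cA$ and an integer $z$ with the following property. If $\mathsf M$ halts when started with empty registers, then $V_R(\cA)=0$. Otherwise $V_R(\cA)\cong R$, with generator $e_z$.
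\end{lemma}

\begin{proof}
Consider a machine with states $0,\ldots,S-1$ and registers $x_1,\ldots,x_r\ge0$. Let $p_1,\ldots,p_r$ be distinct primes, with product $\Pi$. Every integer is uniquely of the form $\langle s,n\rangle:=Sn+s$ with $s$ a state. We translate the instruction of state $s$ into rules as follows.
\begin{itemize}
\item ``Increase $x_i$ and go to $s'$'' becomes $\langle s,n\rangle\sim\langle s',p_in\rangle$.
\item ``If $x_i>0$, decrease it and go to $s'$, and otherwise go to $s''$'' becomes $\langle s,p_in\rangle\sim\langle s',n\rangle$ together with $\langle s,p_in+b\rangle\sim\langle s'',p_in+b\rangle$ for $0<b<p_i$.
\item ``Halt'' becomes $\langle s,n\rangle\sim*$.
\end{itemize}
We also add $\langle s,0\rangle\sim*$ for all $s$. These last vertices are adjacent only to one another.

A nonzero $n$ is uniquely of the form $u\,p_1^{x_1}\cdots p_r^{x_r}$ with $u\in\Z$ coprime to $\Pi$. So the rest of the graph consists of one copy, for each $u$, of the graph in which every configuration of the machine is joined to its successor. Two configurations lie in the same component exactly when their runs meet. Hence a component contains a dead vertex exactly when the runs in it halt. A universal machine \cite{Minsky} now gives (a).

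For (b), we apply this translation to a machine $\mathsf M'$. It has the registers of $\mathsf M$, two registers $T$ and $\tau$, and an auxiliary register for copying. Its program is:
\begin{enumerate}
\item Empty all registers except $T$.
\item Increase $T$, and copy it to $\tau$.
\item Run $\mathsf M$ from its initial state. Before each instruction, go to step~1 if $\tau=0$, and decrease $\tau$ otherwise. If $\mathsf M$ halts, halt.
\end{enumerate}
Let $s_0$ be the first state of step~2. Let $\kappa_T$ be the configuration with state $s_0$, the given value of $T$, and all other registers empty. Each step of the program terminates, wherever inside it we start and whatever the registers contain. So every run of $\mathsf M'$ halts or reaches some $\kappa_T$. From $\kappa_T$, the machine halts if $\mathsf M$ halts within $T+1$ instructions, and otherwise it reaches $\kappa_{T+1}$.

If $\mathsf M$ halts, then all runs of $\mathsf M'$ halt, and the module is zero. If not, then for each $u$ exactly one component has no dead vertex, namely that of $\langle s_0,u\rangle$, which represents $\kappa_0$. We merge these components by the additional rules $\langle s_0,\Pi n+b\rangle\sim\langle s_0,1\rangle$, for $0<b<\Pi$ coprime to $\Pi$, and we put $z=\langle s_0,1\rangle$.
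\end{proof}

\subsection{The fiber of a retraction}

Let $B$ and $H$ be $1$-connected pointed CW complexes, and let $F_0$ be the homotopy fiber of the projection $B\vee H\to B$. Let $\rho\colon E\to F_0$ be a pointed map from a connected CW complex, and let $X$ be the mapping cone of the composite $E\to B\vee H$. The map $\rho$ specifies a null-homotopy of $E\to B$, and thus an extension of the projection to a retraction $X\to B$. Let $F$ be the homotopy fiber of this retraction. Then
\begin{equation}\label{e:split}
\pi_j(X)=\pi_j(F)\oplus\pi_j(B),
\end{equation}
and $H_*(\Omega B)$ acts on $\tH_*(F)$ from the right. For $\beta\in\pi_{l+1}(B)$, we write $\bar\beta\in H_l(\Omega B)$ for the Hurewicz image of its adjoint.

\begin{lemma}\label{l:fiber}
{\rm(a)} There is an exact sequence of $H_*(\Omega B)$-modules
\[
\cdots\to\tH_j(E\wedge\Omega B_+)\xrightarrow{\ \partial\ }\tH_j(H\wedge\Omega B_+)\to\tH_j(F)\to\tH_{j-1}(E\wedge\Omega B_+)\to\cdots.
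\]
The second term is $\tH_j(F_0)$, and $\partial$ restricts to $\rho_*$ on $\tH_*(E)$.

{\rm(b)} For $\theta\in\pi_j(F)$ and $\beta\in\pi_{l+1}(B)$, with $j\ge2$ and $l\ge1$, the Whitehead product $[\theta,\beta]$ lies in $\pi_{j+l}(F)$. Its Hurewicz image in $F$ is $\pm\hur(\theta)\cdot\bar\beta$, where the sign depends only on $j$ and $l$.
\end{lemma}

\begin{proof}
The space $F$ is the pullback to $X$ of the path fibration of $B$. Its part over $B$ is contractible, and its part over $H$ is $H\times\Omega B$. Hence $F_0\simeq H\wedge\Omega B_+$. Over the cone on $E$ the fibration is trivial, so the cofiber of $F_0\to F$ is $\Sigma E\wedge\Omega B_+$. These identifications respect the action of $\Omega B$, and (a) is the exact sequence of the pair $(F,F_0)$.

The product in (b) maps to zero in $B$, so it lies in $\pi_{j+l}(F)$. By naturality, it suffices to prove the formula for $X=S^j\vee S^{l+1}$ and $B=S^{l+1}$, with $\theta$ and $\beta$ the two inclusions. There $\tH_{j+l}(F)\cong\Z$ is generated by $\hur(\theta)\cdot\bar\beta$. Attaching a cell along $[\theta,\beta]$ gives $S^j\times S^{l+1}$, whose fiber over $B$ is $S^j$. By (a), $\hur[\theta,\beta]$ is therefore also a generator.
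\end{proof}

\subsection{Large primes}

We write $M(R,j)$ for $S^j$ if $R=\Z$, and for the Moore space $S^j\cup_pe^{j+1}$ if $R=\Z/p$.

\begin{lemma}\label{l:tame}
Let $k\ge2$, and let $p>2^k$ be a prime.

{\rm(a)} Let $C$ be a wedge of copies of $M(\Z/p,l+1)$, $l\ge1$. If $k-1$ lies in none of the intervals $[rl,\,r(l+1)]$, $r\ge1$, then $\pi_k(C)=0$.

{\rm(b)} Let $F$ be $(m-1)$-connected, $m\ge2$, with $p$-primary torsion reduced homology. If $k\le 2m-2$, then $\hur\colon\pi_k(F)\to H_k(F)$ is an isomorphism.
\end{lemma}

\begin{proof}
In both parts the homotopy groups are $p$-primary torsion by Serre's theorem, so we may localize at $p$.

(a) Let $G$ be the Kan loop group of a reduced simplicial model of $C$. It is a connected free simplicial group with $\pi_{k-1}(G)=\pi_k(C)$. By Curtis's theorem \cite{Curtis}, the $r$th term of its lower central series is $\lfloor\log_2r\rfloor$-connected. It thus suffices to show that $\pi_{k-1}$ vanishes $p$-locally on the $r$th quotient of this series, for every $r<2^k$.

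That quotient is the degree $r$ part of the free Lie ring on the abelianization $G^{\rm ab}$. Since $r$ is invertible in $\Z_{(p)}$, the Dynkin idempotent makes it $p$-locally a retract of $(G^{\rm ab})^{\otimes r}$. The homotopy of $G^{\rm ab}$ is $\tH_{*+1}(C)$, so its chain complex is equivalent to a free complex in degrees $l$ and $l+1$. By the Eilenberg--Zilber theorem, the homotopy of $(G^{\rm ab})^{\otimes r}$ lies in degrees from $rl$ to $r(l+1)$.

(b) By Freudenthal's theorem, $\pi_k(F)$ is the stable homotopy group. The stable stems have no $p$-torsion in degrees below $2p-3$. So the Atiyah--Hirzebruch spectral sequence identifies this group with $H_k(F)$.
\end{proof}

\section{The complex of an affine system}\label{s:complex}

Fix an affine system $\cA$, a ring $R\in\{\Z,\Z/p\}$, and integers $m\ge2$ and $\lambda,\mu\ge1$. Put $k=m+\lambda+\mu$ and $V=V_R(\cA)$. Let $A$ be the finite set consisting of $1$ and all the coefficients $a,a'$ that occur in the rules.

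\subsection{The construction}

\heading{Lines.}
We start with the product
\[
\bigl(S^1\vee M(R,\mu+1)\bigr)\times\bigl(S^1\vee M(R,\lambda+1)\bigr).
\]
It contains the torus $T^2=S^1\times S^1$, which carries its fundamental group $\Z^2$. For each $a\in A$ we attach a copy of $S^1\times M(R,m)$, gluing $S^1\times\{*\}$ to a loop of class $(-a,1)$ in $T^2$. Call the result $Y_0$. Its fundamental group is still $\Z^2$.

In the universal cover of $Y_0$, each of these circles unwinds to copies of $\R$. Contracting them gives a $\Z^2$-equivariant map, which is a homotopy equivalence, onto
\[
X_0=(C\times D)\vee H .
\]
Here $C$, $D$ and $H$ are wedges of copies of $M(R,\lambda+1)$, $M(R,\mu+1)$ and $M(R,m)$, respectively. The summands of $C$ and of $D$ are indexed by $\Z$. Those of $H$ are indexed by pairs $(a,z)\in A\times\Z$, because the cosets of $\langle(-a,1)\rangle$ in $\Z^2$ are the level sets of $(x,y)\mapsto x+ay$. We denote the bottom spheres of the summands by
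\[
c_j\in\pi_{\lambda+1}(X_0),\qquad d_i\in\pi_{\mu+1}(X_0),\qquad h^a_z\in\pi_m(X_0).
\]
An element $(x,y)\in\Z^2$ acts by
\[
c_j\mapsto c_{j+y},\qquad d_i\mapsto d_{i+x},\qquad h^a_z\mapsto h^a_{z+x+ay}.
\]
So $c_j$ behaves like a horizontal line, $d_i$ like a vertical line, and $h^a_z$ like the line $x+ay=z$. The product structure gives $[c_j,d_i]=0$ for all $i$ and $j$.

\heading{Relations.}
The complex $Y=Y(\cA)$ is obtained from $Y_0$ by attaching cones along the following finitely many maps:
\begin{align*}
&[h^a_0,c_0]-[h^1_0,c_0] &&\text{for each } a\in A\setminus\{1\},\\
&[h^a_b,d_0]-[h^{a'}_{b'},d_0] &&\text{for each rule } an+b\sim a'n+b',\\
&[h^a_b,d_0] &&\text{for each rule } an+b\sim *.
\end{align*}
For $R=\Z$ these are maps of spheres. For $R=\Z/p$ we use generalized Whitehead products, with the whole Moore space in place of its bottom sphere $h^a_z$. In both cases the domain is $M(R,m+\lambda)$ in the first line and $M(R,m+\mu)$ in the other two, and the restriction to the bottom sphere is the class displayed.

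We have $\pi_1(Y)=\Z^2$. The universal cover of $Y$ is homotopy equivalent to the space $X$ obtained from $X_0$ by attaching cones along all translates of these maps. For $z\in\Z$ we define
\[
\xi_z=[[h^1_z,c_0],d_0]\in\pi_k(X)=\pi_k(Y).
\]

All the maps used are explicit composites of a few fixed piecewise linear maps: pinch maps, Whitehead product maps, and maps that drag the base point along a loop. By simplicial approximation, a triangulation of $Y$ can be computed from $\cA$, and a simplicial representative of $\xi_z$ can be computed from $z$.

\subsection{The homotopy group}

Let $V[\Z^2]$ be the direct sum of copies of $V$ indexed by $\Z^2$. The group $\Z^2$ acts on it by translating the index.

\begin{prop}\label{p:main}
There is a $\Z^2$-equivariant homomorphism $\Psi\colon V[\Z^2]\to\pi_k(Y)$ that sends the element $e_z$ of the copy $(0,0)$ to $\xi_z$. Moreover:
\begin{enumerate}
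\item[\rm(a)] If $R=\Z$, then $\Psi$ is injective.
\item[\rm(b)] If $R=\Z/p$ with $p>2^k$, and if $\lambda=2t$, $\mu=3t$ for an integer $t\ge5$ with $10t+7\le k\le12t$, then $\Psi$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
\heading{Monomials.}
Let $U$ be the free $R$-module on the symbols $h^a_zc_jd_i$, which we call \emph{monomials}. Translate each attaching map by $(x,y)$, and multiply it formally by a letter of the missing kind. This gives the elements
\begin{align}
&h^a_{x+ay}\,c_y\,d_i-h^1_{x+y}\,c_y\,d_i,\label{e:hor}\\
&h^a_{b+x+ay}\,c_j\,d_x-h^{a'}_{b'+x+a'y}\,c_j\,d_x,\label{e:ver}
\end{align}
where $x,y,i,j$ range over $\Z$. For a rule $an+b\sim*$, the second term of \eqref{e:ver} is omitted. Let $N\subseteq U$ be the span of all these elements.

Give the monomial $h^a_zc_jd_i$ the \emph{position} $(i,j)$ and the \emph{size} $z-i-aj$. A monomial is determined by $a$, its position and its size. The action of $\Z^2$ translates positions and preserves sizes.

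Both terms of \eqref{e:hor} have position $(i,y)$ and size $x-i$. So these relations identify exactly the monomials that have the same position and the same size. Both terms of \eqref{e:ver} have position $(x,j)$, and their sizes are $an+b$ and $a'n+b'$, where $n=y-j$. So these relations impose the rules of $\cA$ at every position. Therefore
\[
U/N\cong V[\Z^2].
\]

\heading{The map $\Psi$.}
We send $h^a_zc_jd_i$ to $[[h^a_z,c_j],d_i]\in\pi_k(X)$. This defines a homomorphism on $U$, because for $R=\Z/p$ the class $h^a_z$ is killed by $p$. It vanishes on \eqref{e:hor}, by the cones of the first kind and bilinearity. Since $[c_j,d_i]=0$, the Jacobi identity gives
\[
[[h^a_z,c_j],d_i]=\pm[[h^a_z,d_i],c_j],
\]
with a sign that depends only on the dimensions. So it vanishes on \eqref{e:ver} as well, by the remaining cones. We obtain an equivariant map $\Psi$ on $U/N$.

\heading{Passing to homology.}
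Put $B=C\times D$, and let $E$ be the wedge of the domains of all translates of the attaching maps. Each of these maps becomes null-homotopic in $B$, so it lifts to the fiber $F_0$ of $X_0\to B$. We are thus in the setting of Lemma~\ref{l:fiber}, and $\Psi$ takes values in $\pi_k(F)$.

Identify the monomial $h^a_zc_jd_i$ with the class
\[
\hur(h^a_z)\cdot\bar c_j\cdot\bar d_i\in\tH_k(H\wedge\Omega B_+).
\]
By Lemma~\ref{l:fiber}(b), $\hur\circ\Psi$ is, up to one overall sign, the map that sends each monomial to its image in $H_k(F)$.

The classes $\bar c_j$ and $\bar d_i$ commute up to sign in $H_*(\Omega C\times\Omega D)$. So Lemma~\ref{l:fiber} also describes $\partial$. It sends the bottom class of a summand of $E$ of the first kind, multiplied by $\bar d_i$, to $\pm$\eqref{e:hor}. It sends the bottom class of any other summand, multiplied by $\bar c_j$, to $\pm$\eqref{e:ver}.

\heading{Proof of (a).}
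By the Bott--Samelson theorem, $H_*(\Omega B)$ is the tensor product of the free associative algebras on the $\bar c_j$ and on the $\bar d_i$. We give it a bigrading by counting letters of the two kinds. The source and the target of $\partial$ are free modules over it. Assign bidegree $(0,0)$ to the generators that come from $H$. Assign bidegree $(1,0)$ to the spheres of $E$ of the first kind, and $(0,1)$ to the others. Then $\partial$ preserves the bidegree.

In bidegree $(1,1)$, the target of $\partial$ is $U$ and its image is $N$. The cokernel of $\partial$ embeds in $\tH_*(F)$. Hence $\hur\circ\Psi$ is injective, and so is $\Psi$.

\heading{Proof of (b).}
We use the James cell structures on $\Omega C$ and $\Omega D$, whose cells are words in the desuspended cells of $C$ and of $D$. A cell of $H\wedge\Omega B_+$ with $r$ letters from $C$ and $s$ letters from $D$ has dimension
\[
m+2tr+3ts+\varepsilon,\qquad 0\le\varepsilon\le r+s+1,
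\]
where $\varepsilon$ counts the factors that are top cells of Moore spaces. The same formula holds for $E\wedge\Omega B_+$, if we count one additional letter for the summand of $E$, as in the bigrading above.

Now $k=m+5t$. For $(r,s)=(0,0),(1,0),(0,1),(2,0)$, the dimension is at most $m+4t+3\le k-2$. For all other $(r,s)\ne(1,1)$, it is at least $m+6t>k+1$. So neither space has cells of dimension $k-1$, and all their cells of dimensions $k$ and $k+1$ have $(r,s)=(1,1)$.

The $k$-cells of $H\wedge\Omega B_+$ are the monomials, and its $(k+1)$-cells have as boundaries the monomials multiplied by $\pm p$. Hence $\tH_k(H\wedge\Omega B_+)=U$. The $k$-cells of $E\wedge\Omega B_+$ are the products on which we evaluated $\partial$, so the image of $\partial$ in degree $k$ is $N$. Finally, $\tH_{k-1}(E\wedge\Omega B_+)=0$. By Lemma~\ref{l:fiber}(a), the map
\[
\hur\circ\Psi\colon U/N\to H_k(F)
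\]
is an isomorphism.

The space $F$ is $1$-connected by \eqref{e:split}. By the same exact sequence, its reduced homology is $p$-primary torsion and vanishes below degree $m$. We have $2m-2=2k-10t-2\ge k$. So $\pi_k(F)\cong H_k(F)$ by Lemma~\ref{l:tame}(b), and $\Psi$ is an isomorphism onto $\pi_k(F)$.

By \eqref{e:split}, it remains to show that $\pi_k(B)=\pi_k(C)\oplus\pi_k(D)$ is zero. We have
\[
5(\lambda+1)<k-1<6\lambda\qquad\text{and}\qquad 3(\mu+1)<k-1<4\mu .
\]
So both summands vanish by Lemma~\ref{l:tame}(a).
\end{proof}

For the example in the introduction, take $R=\Z$, $m=2$, $\lambda=\mu=1$, and the two rules $2n\sim n$ and $2n+1\sim3n+2$. By part (a), $\xi_z=\xi_1$ if and only if the Collatz orbit of $z$ reaches~$1$.

\section{Undecidability}

\begin{proof}[Proof of Theorem~\ref{t:word}]
Take the system $\cA$ of Lemma~\ref{l:affine}(a), with $R=\Z$, $\lambda=\mu=1$ and $m=k-2$. The complex $Y(\cA)$ has dimension $k$. The group $V$ is free Abelian. So by Proposition~\ref{p:main}(a), $\xi_z$ is zero if $e_z=0$, and has infinite order otherwise. This proves the theorem for $\Gamma=\Z^2$.

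In general, let $K$ be a finite $2$-complex with fundamental group $\Gamma$, and choose a simplicial map $T^2\to K$ that is injective on $\pi_1$. Let $Y$ be the union of its mapping cylinder and $Y(\cA)$ along $T^2$. Then $\dim Y=k$, and $\pi_1(Y)=\Gamma$ by van Kampen's theorem.

The universal cover of $Y$ consists of the universal cover of the mapping cylinder, with copies of the universal cover of $Y(\cA)$ attached along disjoint planes. Since planes are contractible, it is homotopy equivalent to the wedge of these pieces. So $\pi_k(Y(\cA))\to\pi_k(Y)$ is injective, and the same classes $\xi_z$ can be used.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:type}]
Put $t=\lfloor(k-7)/10\rfloor$. Then $t\ge8$, and $10t+7\le k\le10t+16\le12t$. Given a register machine $\mathsf M$, compute $\cA$ and $z$ as in Lemma~\ref{l:affine}(b). Build $Y(\cA)$ with $R=\Z/p$, $\lambda=2t$, $\mu=3t$ and $m=k-5t$.

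By Proposition~\ref{p:main}(b), $\pi_k(Y(\cA))$ is zero if $\mathsf M$ halts. Otherwise it is the group ring $(\Z/p)[\Z^2]$, generated as a module by $\xi_z$. Attach two $(k+1)$-cells along the classes $g\xi_z-\xi_z$, for $g=(1,0)$ and $g=(0,1)$. This divides $\pi_k$ by the submodule that the two classes generate. The resulting complex has fundamental group $\Z^2$. Its $k$th homotopy group is $0$ if $\mathsf M$ halts, and $\Z/p$ if it does not.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:man}]
Take $Y$ and the classes $\xi_z$ from the proof of Theorem~\ref{t:word}, with $k=4$. Put
\[
K_z=Y\cup_{\xi_z}e^5,\qquad K=Y\vee S^5 .
\]
Call a space \emph{spherical} if the Hurewicz map $\pi_5\to H_5$ of its universal cover is onto. This property is a homotopy invariant.

We denote universal covers by a tilde. Since $\dim Y=4$, we have $H_5(\tilde Y)=0$. Since $\xi_z$ is a Whitehead product, it is zero in $H_4(\tilde Y)$. With the relative Hurewicz theorem, this gives
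\[
H_5(\tilde K_z)\cong H_5(\tilde K_z,\tilde Y)\cong\pi_5(\tilde K_z,\tilde Y)\cong\Z[\Gamma].
\]
By the homotopy sequence of the pair, the image of $\pi_5(\tilde K_z)$ in this module is the annihilator of $\xi_z$. So $K_z$ is spherical if and only if $\xi_z=0$. Likewise, $K$ is spherical.

Embed triangulations of $K_z$ and $K$ in $\R^{d+1}$ by general position, and let $M_z$ and $M$ be the boundaries of their regular neighborhoods. A triangulation of $M_z$ can be computed from $z$. By general position again, the inclusion of each boundary into its neighborhood is $(d-5)$-connected, and $d-5\ge6$. So both manifolds have fundamental group $\Gamma$, the manifold $M$ is spherical, and $M_z$ is spherical if and only if $\xi_z=0$. In particular, if $\xi_z\ne0$, then $M_z$ is not homotopy equivalent to $M$.

If $\xi_z=0$, then $K_z$ and $K$ are simple homotopy equivalent. Simple homotopy equivalent finite $5$-complexes have PL homeomorphic regular neighborhoods in a Euclidean space of dimension at least $12$, by the uniqueness of stable thickenings \cite{Wall}. So $M_z$ is PL homeomorphic to $M$. An algorithm for any of the three equivalence relations would thus decide whether $\xi_z=0$.
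\end{proof}

\section{Virtually free fundamental groups}

We reduce the problem to one about a single finite $1$-connected complex. A \emph{splitting} $\cG$ consists of finite $1$-connected complexes $W,Z_1,\ldots,Z_r$ and maps $u_s,v_s\colon Z_s\to W$. Its \emph{realization} $|\cG|$ is obtained from $W$ by attaching each cylinder $Z_s\times[0,1]$, along $u_s$ at one end and along $v_s$ at the other. We fix $k\ge2$. We call $\cG$ \emph{reduced} if all the $u_s$ and $v_s$ are injective on $\pi_j\otimes\Q$ for $2\le j\le k$.

\begin{lemma}\label{l:fold}
Let $Y$ be a connected finite complex with free fundamental group, and let $f\colon S^k\to Y$. There are a reduced splitting $\cG$, a map $f'\colon S^k\to W$, and a homotopy equivalence $|\cG|\to Y$ whose composite with $f'$ is freely homotopic to $f$.
\end{lemma}

\begin{proof}
\heading{A first splitting.}
By trading cells \cite[\S7]{Cohen}, we may assume that $Y$ is a finite CW complex whose $1$-skeleton is a wedge of $r$ circles forming a basis of $\pi_1(Y)$. The $1$-skeleton of the universal cover $\tilde Y$ is then a tree $T$.

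For a cell $\sigma$ of $\tilde Y$, consider the smallest subcomplex containing $\sigma$, and let $T_\sigma$ be its $1$-skeleton. This is a finite subtree of $T$. For a finite subtree $S$, the cells with $T_\sigma\subseteq S$ form a finite subcomplex $\tilde Y_S$. Its $1$-skeleton is $S$, so it is $1$-connected.

Choose $\ell\ge1$ at least as large as the diameters of all the $T_\sigma$. For a vertex $w$ of $T$, put $W_w=\tilde Y_S$, where $S$ is the ball of radius $\ell$ around $w$. By increasing $\ell$, we may assume that a lift of $f$ lies in some $W_w$. For an edge $ww'$ put $Z_{ww'}=W_w\cap W_{w'}$, which is again of the form $\tilde Y_S$.

Join the spaces $W_w$ by the cylinders $Z_{ww'}\times[0,1]$. The result projects onto $\tilde Y$. The fiber over a point of an open cell $\sigma$ is the subtree spanned by the vertices $w$ with $\sigma\subseteq W_w$. This is a nonempty intersection of balls, and so it is contractible. By induction on cells, the projection is a homotopy equivalence. It is equivariant for the free actions of $\pi_1(Y)$. Passing to quotients, we get a splitting with all the required properties, except that it may not be reduced.

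\heading{Folding.}
Suppose that $u_s$, say, is not injective on $\pi_j\otimes\Q$, where $2\le j\le k$. Then some $\alpha\in\pi_j(Z_s)$ of infinite order becomes zero under $u_s$. Replace $Z_s$ and $W$ by
\[
Z_s\cup_\alpha e^{j+1}\qquad\text{and}\qquad W\cup_{v_s\alpha}e^{j+1}.
\]
Extend $u_s$ by a null-homotopy of $u_s\alpha$ in the old $W$, and extend $v_s$ by the identity on the new cell. The realization gains the cell $e^{j+1}\times[0,1]$ together with its free face $e^{j+1}\times\{1\}$. So it deformation retracts to the old realization, and we can keep $f'$.

This operation lowers $\rank\pi_j(Z_s)$ by one. It changes neither the lower homotopy groups of $Z_s$ nor the other spaces $Z_{s'}$. So the vector of nonnegative integers
\[
\Bigl(\sum_s\rank\pi_2(Z_s),\ \ldots,\ \sum_s\rank\pi_k(Z_s)\Bigr)
\]
decreases lexicographically. After finitely many operations the splitting is reduced.
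\end{proof}

\begin{lemma}\label{l:inj}
If $\cG$ is reduced, then $\pi_k(W)\otimes\Q\to\pi_k(|\cG|)\otimes\Q$ is injective.
\end{lemma}

\begin{proof}
In this proof, homology is rational. Replace $W$ and all the $Z_s$ by their functorial $k$th Postnikov sections. This preserves $\pi_k(W)$, and the old realization maps to the new one. So it suffices to prove the claim for the new spaces. Now the maps $u_s$ and $v_s$ are injective on all rational homotopy groups.

We use local systems of rational chain complexes, in the homotopy coherent sense. On a connected pointed space $P$, these are the same as differential graded modules over $C_*(\Omega P)$. They can be glued along homotopy colimits \cite{Lurie}. Let $L$ be a nonnegatively graded vector space of countably infinite dimension in each degree, and let $\cF_P$ be the free module $C_*(\Omega P)\otimes L$.

Let $u\colon Z\to W$ be one of the maps of the splitting. By the Milnor--Moore theorem \cite{MM}, $H_*(\Omega Z)$ and $H_*(\Omega W)$ are the enveloping algebras of the rational homotopy Lie algebras, and $u$ embeds one Lie algebra in the other. By the Poincar\'e--Birkhoff--Witt theorem, $H_*(\Omega W)$ is a free $H_*(\Omega Z)$-module. It is free on a nonnegatively graded vector space $J$ of finite type, with $J_0=\Q$.

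A differential graded module with free homology is equivalent to a free module. Since $J\otimes L\cong L$, we obtain
\[
u^*\cF_W\simeq C_*(\Omega Z)\otimes J\otimes L\simeq\cF_Z .
\]
In particular $u_s^*\cF_W\simeq v_s^*\cF_W$ for every $s$. Gluing along these equivalences extends $\cF_W$ to a local system on $|\cG|$.

The action of $H_*(\Omega W)$ on $H_*(\Omega W)\otimes L$ therefore factors through $H_*(\Omega|\cG|)$. This action is faithful, so $H_*(\Omega W)\to H_*(\Omega|\cG|)$ is injective. By Milnor--Moore again, $\pi_k(W)\otimes\Q$ embeds in $H_{k-1}(\Omega W)$. The lemma follows from the naturality of the Hurewicz map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Let $Z$ be a finite $1$-connected complex. Given finitely many maps $S^j\to Z$, we can compute the rank of the subgroup of $\pi_j(Z)$ that they generate. Indeed, it is the amount by which $\rank\pi_j$ drops when cells are attached along them, and these ranks are computable \cite{Brown,CKMVW}. By enumerating maps, we can thus find a basis of $\pi_j(Z)\otimes\Q$, and we can test whether its image in another finite $1$-connected complex is linearly independent. So it is decidable whether a splitting is reduced.

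The algorithm enumerates all collections of the following finite data:
\begin{itemize}
\item a connected finite covering $Y'\to Y$;
\item a simplicial splitting $\cG$, with null-homotopies that certify the $1$-connectedness of its spaces;
\item a simplicial map $f'$ from a subdivided $k$-sphere to $W$;
\item simplicial maps and homotopies, defined on subdivisions, that certify a homotopy equivalence $|\cG|\to Y'$ and a free homotopy between $f$ and the image of $f'$ in $Y$.
\end{itemize}
It stops at the first collection in which $\cG$ is reduced. Such a collection exists by simplicial approximation and Lemma~\ref{l:fold}, applied to a lift of $f$ to a finite cover with free fundamental group.

By Lemma~\ref{l:inj}, $[f]$ has finite order in $\pi_k(Y)$ if and only if $[f']$ has finite order in $\pi_k(W)$. The latter is decided by one more rank computation.
\end{proof}

\end{document}
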